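\documentclass[12pt,twoside,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[mathscr]{eucal}
\usepackage{enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\strip}{\mathscr{A}}
\newcommand{\En}{\mathscr{E}}
\newcommand{\Dy}{\mathscr{D}}
\newcommand{\Mov}{\mathscr{S}}
\newcommand{\Ind}{\mathscr{M}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
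\DeclareMathOperator*{\Av}{Av}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title[Localization in an arbitrary background]{Anderson localization for quasi-periodic Schr\"odinger operators in an arbitrary bounded background}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We add an arbitrary bounded sequence to a one-frequency analytic quasi-periodic potential, and we shift its phase by an arbitrary amount at each site. We prove that above a coupling threshold independent of the frequency, the resulting Schr\"odinger operator is localized for almost every phase and frequency. For the almost Mathieu operator the threshold is the critical coupling, however large the background. As a special case we obtain localization for skew-shift potentials in every dimension and at every frequency of the skew-shift.
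\end{abstract}

\maketitle

\section{Introduction and statement}\label{introduction}

A one-frequency quasi-periodic Schr\"odinger operator acts on $l^2(\Z)$ by
$$[H\psi]_n := \psi_{n+1}+\psi_{n-1}+\la\, v(\theta+n\om)\,\psi_n .$$
Here $v$ is a real analytic function on $\T=\R/\Z$, $\la\in\R$ is the coupling, $\theta\in\T$ is the phase and $\om\in\T$ is the frequency. The choice $v(x)=2\cos 2\pi x$ gives the almost Mathieu operator. At large coupling, and for typical $(\theta,\om)$, such a potential localizes all states, just as an independent random potential does.

An independent random potential keeps this property when it is added to any fixed bounded sequence. We ask whether a quasi-periodic potential, which has only two random parameters, is equally robust.

Let $(W_n)_{n\in\Z}$ and $(\phi_n)_{n\in\Z}$ be real sequences, the first of them bounded. We call this pair a \emph{background}, and we consider the operator
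\begin{equation}\label{op}
[H(\theta,\om)\psi]_n := \psi_{n+1}+\psi_{n-1}+\bigl(W_n+\la\, v(\theta+n\om+\phi_n)\bigr)\psi_n .
\end{equation}
No smallness, decay, recurrence or stationarity is required of the background.

\begin{definition}
Given $\ga>0$, an operator is \emph{localized with rate $\ga$} in an open set $U\subset\R$ if its spectrum in $U$ is pure point and each eigenfunction with eigenvalue in $U$ obeys
$$\limsup_{\abs{n}\to\infty}\frac{1}{\abs{n}}\log\abs{\psi_n}\le-\ga .$$
We omit $U$ when $U=\R$.
\end{definition}

The answer to our question is the following.

\begin{theorem}\label{thm}
Fix any background. In each of the two cases below, the operator~\eqref{op} is localized with rate $\ga$ for almost every $(\theta,\om)\in\T^2$.
\begin{enumerate}[(a)]
\item The function $v$ is a real trigonometric polynomial of degree $d\ge1$, and $\ga:=\log\abs{\la\,\hat v(d)}>0$. For the almost Mathieu operator this means $\abs{\la}>1$ and $\ga=\log\abs{\la}$.
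\item The function $v$ is real analytic and non-constant, $\abs{\la}\ge\la_0\,(1+\norm{W}_\infty)$, and $\ga:=\log\abs{\la}-C_v>0$. The constants $\la_0$ and $C_v$ depend only on $v$.
\end{enumerate}
\end{theorem}

\begin{remark}
With no background, these statements are due to S.~Jitomirskaya~\cite{J} for the almost Mathieu operator and to J.~Bourgain and M.~Goldstein~\cite{BG} in general. S.~Klein~\cite{K} treated block Jacobi operators. Recent work~\cite{CSZ,LWYZ} gives localization for general analytic potentials at a fixed Diophantine frequency. In all these papers, a translation of the lattice amounts to a change of the phase.

The closest stability result that we know is due to D.~Damanik, X.~Li, J.~You and Q.~Zhou~\cite{DLYZ}. They show that localization at a fixed phase and almost every frequency, in the regime of positive Lyapunov exponent, survives an \emph{exponentially decaying} $W$. Periodic backgrounds are studied in~\cite{DFG}. Theorem~\ref{thm} discards a null set of phases, and in return it needs no structure of $W$ at all. For independent random potentials, arbitrary bounded backgrounds are covered by A.~Gorodetski and V.~Kleptsyn~\cite{GK}; see also~\cite{Hurtado}.
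\end{remark}

\begin{remark}
Let $T(x_1,\ldots,x_m)=(x_1+\alpha,\,x_2+x_1,\ldots,x_m+x_{m-1})$ be the skew-shift on $\T^m$, $m\ge2$. The last coordinate of $T^nx$ is $x_m+n\,x_{m-1}+\phi_n$, where $\phi_n$ depends only on $\alpha,x_1,\ldots,x_{m-2}$. So for $\abs{\la}>1$ the potential $2\la\cos 2\pi (T^nx)_m$ produces localization for \emph{every} $\alpha,x_1,\ldots,x_{m-2}$ and almost every $(x_{m-1},x_m)$. In particular, a Liouville $\alpha$ does not destroy localization. The theorem of J.~Bourgain, M.~Goldstein and W.~Schlag~\cite{BGS} allows any non-constant analytic function on $\T^2$, but it is perturbative and it excludes a set of parameters of positive measure. Non-perturbative positivity of the Lyapunov exponent for skew-shifts is discussed in~\cite{Tao}.
\end{remark}

\begin{remark}
For the almost Mathieu operator, both the threshold and the rate in Theorem~\ref{thm} are optimal, as the case of no background shows~\cite{J}. The exceptional set has to depend on the background. Indeed, for any given $\om$, the choice $W_n=0$, $\phi_n=-n\om$ makes the potential constant for every $\theta$.
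\end{remark}

The proof takes place in a wider setting, which is also lighter in notation. Let $\strip_r:=\{z\in\CC/\Z\colon\abs{\im z}<r\}$. Let $(f_n)_{n\in\Z}$ be a uniformly bounded sequence of holomorphic functions on $\strip_r$, real on $\T$. From now on $H=H(\theta,\om)$ denotes the Schr\"odinger operator with potential
$$V_n:=f_n(\theta+n\om).$$
The operator~\eqref{op} corresponds to $f_n(z)=W_n+\la v(z+\phi_n)$. For a finite interval $J\subset\Z$, let $H_J$ be the restriction of $H$ to $l^2(J)$, and let
$$P_J(\theta,\om,E):=\det\,[E-H_J(\theta,\om)],\qquad P_\emptyset:=1,$$
be the Dirichlet determinant. It is holomorphic in $\theta\in\strip_r$.

\begin{theorem}\label{general thm}
Let $\En\subset\R$ be a compact interval. Assume that there are $h\in(0,r)$ and $\ga>0$ such that for all $E\in\En$,
\begin{subequations}\label{assumptions}
\begin{align}
\abs{f_n(x+ih)-E}&\ge3 &&\text{for all } n\in\Z,\ x\in\T, \label{H1}\\
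\int_\T\log\abs{P_J(\theta,\om,E)}\,d\theta&\ge\ga\,\abs{J} &&\text{for all } J \text{ and all } \om\in\T. \label{H2}
\end{align}
\end{subequations}
Then for almost every $(\theta,\om)$, the operator $H(\theta,\om)$ is localized with rate $\ga$ in the interior of $\En$.
\end{theorem}

Our starting point is the main idea of~\cite{K}, which has its roots in \cite{Herman,SS,DK}. On a suitable complex circle the matrix $H_J-E$ is dominated by its diagonal, and Hardy's convexity theorem carries the resulting lower bound on $P_J$ back to $\T$, in the mean. This argument uses no relation between different sites, so a background does not affect it (see Section~\ref{lower-bound}).

The difficulty is to pass from the mean to most phases, at all energies. In~\cite{BG,K} this step rests on the near invariance of the relevant functions under $\theta\mapsto\theta+\om$, which a background destroys. We carry the \emph{large deviation estimate itself} from the complex circle to $\T$, in many small steps (see Section~\ref{upper-bound}). Passing from a scale $\ell$ to a fixed power of $\ell$ allows us to lower the circle by about $1/\log\log\ell$. These gains form a harmonic series, so we reach $\T$ after finitely many steps.

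The estimate implies that the eigenvalues seen from the origin move with $\theta$. This motion removes resonances with distant intervals, and Cramer's rule then gives exponential decay (see Section~\ref{localization}).

\section{A mean lower bound on Dirichlet determinants}\label{lower-bound}

Intervals such as $(a,b]$ are intervals of integers whenever they index sites. The transfer matrix over $J=(a,b]$ is
$$M_J:=\begin{bmatrix}E-V_b&-1\\1&0\end{bmatrix}\cdots\begin{bmatrix}E-V_{a+1}&-1\\1&0\end{bmatrix}.$$
It maps $(\psi_{a+1},\psi_a)$ to $(\psi_{b+1},\psi_b)$ when $H\psi=E\psi$. If $\abs{J}\ge2$, then
\begin{equation}\label{entries}
M_J=\begin{bmatrix}P_{(a,b]}&-P_{(a+1,b]}\\ P_{(a,b-1]}&-P_{(a+1,b-1]}\end{bmatrix}.
\end{equation}

Suppose that $\abs{V_n-E}\ge A\ge3$ on $J$, where the $V_n$ may be complex. The recursion $P_{(a,b]}=(E-V_b)P_{(a,b-1]}-P_{(a,b-2]}$ and its mirror image give, by induction on $\abs{J}$,
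\begin{equation}\label{ratio}
\abs{P_{(a,b]}}\ge(A-1)\max\bigl\{\abs{P_{(a,b-1]}},\,\abs{P_{(a+1,b]}}\bigr\}.
\end{equation}

For real $E$ put
$$\Psi_J(y):=\int_\T\log\abs{P_J(x+iy,\om,E)}\,dx .$$
By Hardy's theorem, $\Psi_J$ is convex on $(-r,r)$. It is also even, because $P_J$ is real on $\T$.

\begin{proposition}\label{lower bound prop}
In both cases of Theorem~\ref{thm}, every real $E_0$ with $\abs{E_0}\le2+\norm{W}_\infty+\abs{\la}\norm{v}_\infty$ is interior to an interval $\En$ on which~\eqref{assumptions} holds, with the stated $\ga$.
\end{proposition}

\begin{proof}
(a) Take any compact interval $\En$. Since $\abs{v(x+ih)}\to\infty$ uniformly as $h\to\infty$, condition~\eqref{H1} holds for some large $h$, and we set $r=h+1$. With $w=e^{2\pi i\theta}$, the function $w^{d\abs{J}}P_J$ is a polynomial in $w$ whose constant term has modulus $\abs{\la\hat v(d)}^{\abs{J}}$. The sub-mean value inequality gives~\eqref{H2}, as in~\cite{Herman}.

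(b) We follow~\cite[Section 3]{K}. Let $v$ be holomorphic and bounded on $\strip_r$. For each real $\tau$ the zeros of $v-\tau$ are isolated, so some circle $\im z=h$ with $0<h<r/4$ avoids them. The same circle serves for nearby $\tau$. By compactness, there is $\ep_0=\ep_0(v)\in(0,1]$ such that whenever $\abs{\tau}\le\norm{v}_\infty+1$, some $h\in(0,r/4)$ satisfies
$$\min_{x\in\T}\,\abs{v(x+ih)-\tau}\ge4\ep_0 .$$

Assume that $\ep_0\abs{\la}\ge3+\norm{W}_\infty$. Choose $h$ for $\tau=E_0/\la$, and let $\En$ be the interval with center $E_0$ and radius $\ep_0\abs{\la}$. For $E\in\En$ we have $\abs{f_n(x+ih)-E}\ge2\ep_0\abs{\la}$. This proves~\eqref{H1}, and by~\eqref{ratio} it gives
$$\Psi_J(h)\ge\abs{J}\log(\ep_0\abs{\la}).$$
On the whole strip $\norm{E-H_J}\le C\abs{\la}$ with $C=C(v)$, so $\Psi_J(2h)\le\abs{J}\log(C\abs{\la})$. By convexity,
$$\Psi_J(0)\ge2\Psi_J(h)-\Psi_J(2h)\ge\abs{J}\bigl(\log\abs{\la}-\log(C\ep_0^{-2})\bigr).$$
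It remains to set $C_v=\log(C\ep_0^{-2})$ and to take $\la_0>\max\{3/\ep_0,\,e^{C_v}\}$.
\end{proof}

The interiors of finitely many such intervals cover the spectra of all the operators $H(\theta,\om)$. Hence Theorem~\ref{general thm} implies Theorem~\ref{thm}.

\smallskip

In the rest of the paper we assume~\eqref{assumptions}. Positive constants, denoted by $C$, $c$ and the like, depend only on $r,h,\ga,\En$ and the uniform bound on the $f_n$. For $E\in\En$ define
$$F_J(z):=\log\norm{M_J(z,\om,E)},\qquad \Phi_J(y):=\int_\T F_J(x+iy)\,dx .$$
The function $F_J$ is continuous and subharmonic on $\strip_r$, and $0\le F_J\le C\abs{J}$. If $J',J''$ are adjacent intervals, then
$$D(J',J''):=F_{J'}+F_{J''}-F_{J'\cup J''}\ge0 .$$

\begin{lemma}\label{basic lemma}
For all $\om\in\T$ and $E\in\En$ the following hold.
\begin{enumerate}[(i)]
\item $\Phi_J(y)\ge\ga\abs{J}$ for all $J$ and all $\abs{y}<r$.
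\item If $\abs{J'},\abs{J''}\ge2$, then $D(J',J'')\le1$ on the circle $\im z=h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) An even convex function has its minimum at $0$. Thus $\Phi_J(y)\ge\Psi_J(y)\ge\Psi_J(0)\ge\ga\abs{J}$.

(ii) On this circle~\eqref{ratio} holds with $A=3$. By~\eqref{entries}, $\abs{P_J}\le\norm{M_J}\le\frac54\abs{P_J}$. If $J'=(a,b]$ and $J''=(b,b']$, then
$$P_{J'\cup J''}=P_{J'}P_{J''}-P_{(a,b-1]}\,P_{(b+1,b']},$$
so $\abs{P_{J'\cup J''}}\ge\frac34\abs{P_{J'}P_{J''}}$. Therefore $D(J',J'')\le\log\frac{25}{12}<1$.
\end{proof}

\section{An upper bound on the fluctuations of transfer matrices}\label{upper-bound}

A \emph{window of level $k$} is any interval of $2^k$ consecutive integers. Let $J$ be a window with halves $J',J''$, and let $y\in[0,h]$. We define the \emph{oscillation} and the \emph{defect} of $J$ at height $y$ by
\begin{align*}
\osc(J,y)&:=\max_{E\in\En}\ \frac1{\abs{J}}\int_\T\abs{F_J(x+iy)-\Phi_J(y)}\,dx,\\
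\dft(J,y)&:=\max_{E\in\En}\ \frac1{\abs{J}}\int_\T D(J',J'')(x+iy)\,dx,
\end{align*}
and we let $\err(J,y)$ be the larger of the two. These are continuous functions of $\om$, bounded by $C$. Our goal is to show that $\err(J,0)$ is small for most $\om$.

If $J$ has level $k\ge m$, let $\Dy_m(J)$ be its partition into windows of level $m$. Write $\Av$ for an arithmetic mean, and put
$$\osc_m(J,y):=\max_{E\in\En}\ \frac1{\abs{J}}\int_\T\Bigl|\sum_{B\in\Dy_m(J)}\bigl(F_B(x+iy)-\Phi_B(y)\bigr)\Bigr|\,dx .$$
The triangle inequality gives
\begin{equation}\label{triangle}
\osc_m(J,y)\le\Av_{B\in\Dy_m(J)}\osc(B,y).
\end{equation}
The function $\sum_{B\in\Dy_m(J)}F_B-F_J$ is the sum of the nonnegative functions $D$ produced by successive halvings of $J$. A nonnegative function differs from its mean, in $L^1$, by at most twice that mean. Hence
\begin{equation}\label{telescope}
\osc(J,y)\le\osc_m(J,y)+2\sum_{m<m'\le k}\ \Av_{B\in\Dy_{m'}(J)}\dft(B,y).
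\end{equation}

\subsection{Probabilistic and analytic preliminaries}

If $n\neq n'$, then $\theta+n\om$ and $\theta+n'\om$ are independent and uniformly distributed random variables on $\T^2$. The first lemma draws from this a law of large numbers that is uniform in the energy. It relies on a sampling argument of R.~Dudley~\cite{Dudley} and on the following bound~\cite{Warren,PR}: any $p$ real polynomials of degree at most $d$ on $\R^3$ realize at most $(Cpd)^3$ sign patterns, where $C$ is absolute.

\begin{lemma}\label{LLN}
Let $m$ be large, let $J$ be a window of level $k\ge19m$, and let $y\in[0,h]$. Then
$$\int_\T\osc_m(J,y)\,d\om\le C\,2^{-m}.$$
\end{lemma}

\begin{proof}
Write $s=2^m$ and $K=2^{k-m}\ge s^{18}$. Let $B_j=(n_j,n_j+s]$, $1\le j\le K$, be the elements of $\Dy_m(J)$. Give $X=\{1,\ldots,K\}\times\T$ the uniform probability measure. For $\xi=(\alpha,E)\in\T\times\En$ define a function on $X$ by
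$$G_\xi(j,x):=\frac1s\log\norm{M_{B_j}(x-n_j\alpha+iy,\alpha,E)} .$$
The potential in this transfer matrix takes the values $f_{n_j+n}(x+iy+n\alpha)$, $1\le n\le s$. For $G\in L^1(X)$ let
$$(S_\om G)(\theta):=\frac1K\sum_{j=1}^K\Bigl(G(j,\theta+n_j\om)-\int_\T G(j,x)\,dx\Bigr).$$
Taking $\alpha=\om$, we see that $\osc_m(J,y)\le\sup_\xi\norm{S_\om G_\xi}_{L^1(\T)}$. Moreover,
\begin{equation}\label{two bounds}
\norm{S_\om G}_{L^1(\T)}\le2\norm{G}_{L^1(X)},\qquad \iint\abs{S_\om G}^2\,d\theta\,d\om\le\frac{\norm{G}_\infty^2}{K},
\end{equation}
where the second bound is due to pairwise independence. We will show that the family $\{G_\xi\}$ has a small net in $L^1(X)$.

Replace each $f_n$ by its Fourier partial sum of order $C's$. Since $h<r$, a large enough constant $C'$ ensures that the matrix in the definition of $G_\xi$ changes by at most $\frac12$ in norm. Let $Q_{j,x}(\xi)$ be the squared Hilbert--Schmidt norm of the new matrix. It is a real polynomial of degree at most $Cs^3$ in $(\cos2\pi\alpha,\sin2\pi\alpha,E)$. Put
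$$\tilde G_\xi(j,x):=\frac1{2s}\,\#\{n\ge1\colon e^n\le Q_{j,x}(\xi)\}.$$
Transfer matrices have norm between $1$ and $e^{Cs}$. Therefore $\abs{\tilde G_\xi-G_\xi}\le C/s$, and only integers $n\le Cs$ are counted.

Suppose that $\tilde G_{\xi_1},\ldots,\tilde G_{\xi_R}$, with $R\ge2$, have mutual $L^1$ distances at least $1/s$. Any two of them differ on a set of measure at least $c/s$. Choose $p=\lceil3c^{-1}s\log R\rceil$ independent random points in $X$. The probability that some two of the functions agree at all these points is at most $R^2e^{-cp/s}<1$. So there are $p$ points that distinguish all $R$ functions. The values of $\tilde G_\xi$ at these points are determined by the signs of at most $Cps$ polynomials $Q_{j,x}-e^n$. It follows that
$$R\le(Cps^4)^3\le(Cs^5\log R)^3,$$
and so $R\le s^{16}$ for large $s$.

A maximal $1/s$-separated family is a $1/s$-net. For such a family,~\eqref{two bounds} gives
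\begin{align*}
\int_\T\sup_\xi\norm{S_\om G_\xi}_{L^1}\,d\om
&\le\frac Cs+\Bigl(\sum_{n=1}^R\iint\abs{S_\om\tilde G_{\xi_n}}^2\,d\theta\,d\om\Bigr)^{1/2}\\
&\le\frac Cs+C\Bigl(\frac RK\Bigr)^{1/2}\le\frac{C}{s}. \qedhere
\end{align*}
\end{proof}

The next two lemmas hold for each fixed $\om$. They show how control at one height passes to a nearby height.

\begin{definition}
Let $B,B'$ be adjacent windows of the same length $s$. The pair $(B,B')$ is \emph{good} at $(z,\om,E)$ if
$$F_B\ge\frac{\ga s}2,\qquad F_{B'}\ge\frac{\ga s}2\qquad\text{and}\qquad D(B,B')\le\frac{\ga s}5 .$$
\end{definition}

We use Cartan's estimate in the following form (see~\cite[Lecture 11]{Levin}). Let $w$ be subharmonic in $\abs{\zeta}<20$, with $w\le A$ and $w(0)\ge-1$. Then for $T>0$ the set $\{\abs{\zeta}\le2\colon w(\zeta)<-T\}$ meets every line in length at most $C_Ae^{-c_AT}$, where the constants depend only on $A$.

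\begin{lemma}\label{Cartan lemma}
There are constants $\ep_*,c_1>0$ with the following property. Let $0<\ep\le\ep_*$ and let $y,y'\in[0,h]$ with $\abs{y-y'}\le\ep$. Let $B,B'$ be adjacent windows of the same length, and assume that $\err(J,y)\le\ep^2$ for $J=B$, $B'$ and $B\cup B'$. Then for every $E\in\En$,
$$\meas\{x\in\T\colon(B,B')\text{ is not good at }(x+iy',\om,E)\}\le Ce^{-c_1/\ep}.$$
\end{lemma}

\begin{proof}
Let $J$ be one of the three windows, and set $u=(F_J-\Phi_J(y))/\abs{J}$. Then $u$ is subharmonic, $u\le C$, and $\norm{u(\cdot+iy)}_{L^1}\le\ep^2$. Put $\rho=(r-h)/2$ and assume $20\ep\le\rho$.

Let $U$ be the Poisson integral of $\abs{u(\cdot+iy)}$ in the half-cylinder $\im z>y$. By the maximum principle,
$$u(z)\le U(z)+C\,\frac{\im z-y}{\rho}\qquad\text{for }y\le\im z\le y+\rho .$$
At distance $20\ep$ from the boundary the Poisson kernel is at most $C/\ep$. Hence $u\le C\ep$ on the circle $\im z=y+20\ep$. The same argument applies to the circle $\im z=y-20\ep$, and the maximum principle yields
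\begin{equation}\label{thin strip}
u(z)\le C\ep\qquad\text{for }\abs{\im z-y}\le20\ep .
\end{equation}

Cover $\T$ by $\lceil1/\ep\rceil$ arcs of length $\ep$. Each arc contains a point $x_0$ with $u(x_0+iy)\ge-\ep$. Apply Cartan's estimate to $w(\zeta)=\ep^{-1}u(x_0+iy+\ep\zeta)$ with $T=\ga/(25\ep)$, and sum over the arcs. Together with~\eqref{thin strip}, this shows that for small $\ep$,
$$\abs{F_J(x+iy')-\Phi_J(y)}\le\frac{\ga}{25}\abs{J}$$
for all $x$ outside a set of measure $Ce^{-c_1/\ep}$.

Suppose that this holds for all three windows, and let $s=\abs{B}$. Lemma~\ref{basic lemma}(i) gives $F_B,F_{B'}\ge\ga s/2$. Since $\dft(B\cup B',y)\le\ep^2$, we also have $D(B,B')\le2s\ep^2+\frac4{25}\ga s\le\ga s/5$.
\end{proof}

We recall the avalanche principle of M.~Goldstein and W.~Schlag (see~\cite{GS1}, and~\cite{GS2} for complex matrices). Let $A_1,\ldots,A_K\in{\rm SL}_2(\CC)$, and put $D_j=\log\norm{A_j}+\log\norm{A_{j+1}}-\log\norm{A_{j+1}A_j}$. Assume that $\norm{A_j}\ge\mu>K$ and $D_j<\frac12\log\mu$ for all $j$. Then
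$$\Bigl|\log\norm{A_K\cdots A_1}-\sum_{j=1}^K\log\norm{A_j}+\sum_{j=1}^{K-1}D_j\Bigr|\le C\,\frac K\mu ,$$
with $C$ absolute. Its use to compare means at different scales is familiar from~\cite{GS1,BJ}.

\begin{lemma}\label{AP lemma}
Let $\ep,y,y'$ be as in Lemma~\ref{Cartan lemma}. Let $J$ be a window of large level $k$, let $2\le q\le k/2$ and $K=2^q$, and cut $J$ into consecutive windows $B_1,\ldots,B_K$ of level $k-q$. Assume that $\err(\,\cdot\,,y)\le\ep^2$ for each $B_j$ and each $B_j\cup B_{j+1}$. Then
$$\dft(J,y')\le C\bigl(K^{-1}+Ke^{-c_1/\ep}\bigr).$$
\end{lemma}

\begin{proof}
Fix $E\in\En$, let $s=2^{k-q}\ge K$, and let $J',J''$ be the halves of $J$. By Lemma~\ref{Cartan lemma}, all the pairs $(B_j,B_{j+1})$ are good at $x+iy'$, unless $x$ lies in a set of measure $CKe^{-c_1/\ep}$. On that set we use $D(J',J'')\le C\abs{J}$. Elsewhere, the avalanche principle with $\mu=e^{\ga s/2}$ applies to $J$, $J'$ and $J''$. Subtracting the three formulas, we get
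$$D(J',J'')\le D(B_{K/2},B_{K/2+1})+C\le Cs=C\abs{J}/K .$$
Now integrate in $x$.
\end{proof}

\subsection{The upper bound and the descent to the real circle}

\begin{proposition}\label{upper bound prop}
There is $b>0$ such that every window $J$ of large enough level $k$ satisfies
$$\int_\T\err(J,0)\,d\om\le e^{-k^b}.$$
\end{proposition}

\begin{proof}
The argument runs in stages, indexed by a large integer $\nu$. Put
$$k_\nu:=40^\nu,\qquad\ep_\nu:=\frac{c_0}{\nu},\qquad\text{where }\ c_0:=\frac{c_1}{32\log2}.$$
For $y\in[0,h]$ and $p\ge0$ consider three properties.

\smallskip
\noindent$\sS_\nu(y,p)$: windows $J$ of level in $[k_\nu,2k_\nu]$ have $\err(J,y)\le k_\nu^{-1/2}$.

\noindent$\sR_\nu(y,p)$: windows $J$ of level in $[k_\nu,80k_\nu]$ have $\err(J,y)\le3k_\nu^{-1/2}$.

\noindent$\sA_\nu(y,p)$: windows $J$ of level in $(2k_\nu,80k_\nu]$ have $\dft(J,y)\le k_\nu^{-2}$.
\smallskip

In each case the meaning is that for every such window, the inequality holds for all $\om$ outside a set of measure at most $p$. This set may depend on $J$ and $y$. By Lemma~\ref{basic lemma}(ii), $\sA_\nu(h,0)$ holds for all large $\nu$.

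\smallskip

\emph{Step 1. If $y'\in[0,h]$ and $\abs{y-y'}\le\ep_\nu$, then $\sR_\nu(y,p)$ implies $\sA_\nu(y',2^{16\nu+1}p)$.}

Let $J$ have level in $(2k_\nu,80k_\nu]$. We apply Lemma~\ref{AP lemma} with $q=16\nu$ and $\ep=\ep_\nu$. Its hypothesis involves fewer than $2^{16\nu+1}$ windows, all of level in $[k_\nu,80k_\nu]$, and $3k_\nu^{-1/2}\le\ep_\nu^2$. Since $e^{-c_1/\ep_\nu}=2^{-32\nu}$, its conclusion reads $\dft(J,y')\le2C\,2^{-16\nu}\le k_\nu^{-2}$.

\smallskip

\emph{Step 2. $\sA_\nu(y,p)$ and $\sS_\nu(y,p)$ together imply $\sR_\nu(y,k_\nu^2\,p)$.}

Only the oscillation of windows $J$ of level in $(2k_\nu,80k_\nu]$ has to be estimated. Use~\eqref{telescope} with $m=2k_\nu$. Each defect there is at most $k_\nu^{-2}$, plus $C$ times the indicator of a set of measure at most $p$. So $\sA_\nu(y,p)$ gives
\begin{equation}\label{with X}
\osc(J,y)\le\osc_{2k_\nu}(J,y)+\frac{160}{k_\nu}+X(\om),\qquad X\ge0,\quad\int_\T X\le Ck_\nu\,p .
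\end{equation}
Likewise,~\eqref{triangle} and $\sS_\nu(y,p)$ give $\osc_{2k_\nu}(J,y)\le k_\nu^{-1/2}+X'(\om)$, with $X'\ge0$ and $\int X'\le Cp$. By Markov's inequality, $X+X'\le k_\nu^{-1/2}$ outside a set of measure $Ck_\nu^{3/2}p$. The claim follows.

\smallskip

\emph{Step 3. $\sA_\nu(y,p)$ implies $\sS_{\nu+1}\bigl(y,\,k_\nu^2\,(p+2^{-k_\nu})\bigr)$.}

Let $J$ have level in $[k_{\nu+1},2k_{\nu+1}]=[40k_\nu,80k_\nu]$. Its defect is controlled by $\sA_\nu(y,p)$. For its oscillation we use~\eqref{with X} again. This time Lemma~\ref{LLN} applies with $m=2k_\nu$, so
$$\int_\T\bigl(\osc_{2k_\nu}(J,y)+X\bigr)\,d\om\le C\,(2^{-2k_\nu}+k_\nu\,p).$$
Since $160/k_\nu\le\frac12k_{\nu+1}^{-1/2}$, Markov's inequality proves the claim.

\smallskip

\emph{Step 4. Assume $\sS_\nu(y,p)$ for all $y\in[y_\nu,h]$, where $0\le y_\nu\le h$ and $p\ge2^{-k_\nu}$. Let $y_{\nu+1}=\max\{y_\nu-\ep_\nu,0\}$ and $p'=e^{C\nu^2}p$. Then $\sR_\nu(y,p')$ holds on $[y_\nu,h]$, and $\sS_{\nu+1}(y,p')$ holds on $[y_{\nu+1},h]$.}

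Let $\Gamma=2^{16\nu+1}k_\nu^2\le e^{C\nu}$. We show by induction on $n\ge0$ that $\sA_\nu(y,\Gamma^np)$ holds for all $y\in[y_{\nu+1},h]$ with $y\ge h-n\ep_\nu$. The case $n=0$ follows from $\sA_\nu(h,0)$. Now let $y\in[y_{\nu+1},h]$ with $y\ge h-(n+1)\ep_\nu$, and put $\bar y=\min\{y+\ep_\nu,h\}$. Then $\bar y\ge y_\nu$ and $\bar y\ge h-n\ep_\nu$. Step~2 gives $\sR_\nu(\bar y,k_\nu^2\Gamma^np)$, and Step~1 gives $\sA_\nu(y,\Gamma^{n+1}p)$.

The whole interval $[y_{\nu+1},h]$ is covered when $n=\lceil h/\ep_\nu\rceil\le C\nu$. One more application of Steps~2 and~3 proves the claim.

\smallskip

\emph{Step 5. The real circle is reached.}

Let $a=e^{-h/c_0}$. Given a large $\nu$, start at the stage $\nu_0=\lfloor a\nu\rfloor$, with $y_{\nu_0}=h$. By Step~3 at the stage $\nu_0-1$, the property $\sS_{\nu_0}(h,p_0)$ holds with $p_0=k_{\nu_0}^2\,2^{-k_{\nu_0}/40}$. Apply Step~4 at the stages $\nu_0,\ldots,\nu$. Since
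$$\ep_{\nu_0}+\cdots+\ep_{\nu-1}\ge c_0\log(\nu/\nu_0)\ge h,$$
we have $y_\nu=0$, and we obtain $\sR_\nu(0,e^{C\nu^3}p_0)$. As $k_{\nu_0}\ge k_\nu^a/40$, the factor $e^{C\nu^3}$ is harmless:
$$e^{C\nu^3}p_0\le\exp\bigl(-(80k_\nu)^{a/2}\bigr).$$
Every large integer lies in some $[k_\nu,80k_\nu]$. Let $b'=\min\{a/2,1/8\}$. We conclude that every window $J$ of large level $k$ satisfies
\begin{equation}\label{real circle}
\meas\{\om\colon\err(J,0)>27k^{-1/2}\}\le e^{-k^{b'}}.
\end{equation}

\emph{Step 6. A last improvement.}

Apply Lemma~\ref{AP lemma} with $y=y'=0$, $\ep=6k^{-1/4}$ and $q=\lfloor k^{b'}/2\rfloor$. By~\eqref{real circle}, its hypothesis fails on a set of measure at most $2^{q+1}e^{-(k-q)^{b'}}$. Thus for large $k$,
$$\int_\T\dft(J,0)\,d\om\le C\bigl(2^{-q}+2^qe^{-ck^{1/4}}+2^qe^{-(k-q)^{b'}}\bigr)\le e^{-k^{b'}/4}.$$
Insert this into~\eqref{telescope} with $m=\lfloor k/19\rfloor$, and use Lemma~\ref{LLN}:
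$$\int_\T\osc(J,0)\,d\om\le C\,2^{-k/19}+2k\,e^{-(k/19)^{b'}/4}.$$
The proposition follows with $b=b'/2$.
\end{proof}

\begin{corollary}\label{LDT}
There is $\beta\in(0,\frac12)$ such that for almost every $\om$ the following holds for all $k\ge k_0(\om)$ and all $E\in\En$. The pair of windows $(-2^k,0]$, $(0,2^k]$ is good at $(\theta,\om,E)$ for all $\theta\in\T$ outside a set of measure at most
$$\delta_k:=\exp\bigl(-e^{k^\beta}\bigr).$$
\end{corollary}

\begin{proof}
Use Proposition~\ref{upper bound prop}, Markov's inequality and the Borel--Cantelli lemma. For almost every $\om$ and all large $k$, the two windows and their union have $\err(\,\cdot\,,0)\le e^{-k^b/2}$. Now apply Lemma~\ref{Cartan lemma} with $y=y'=0$ and $\ep=e^{-k^b/4}$, and take $\beta=b/2$.
\end{proof}

\section{Spectral estimates and the proof of localization}\label{localization}

Let $\mu=\mu_{\theta,\om}$ be the sum of the spectral measures of $H(\theta,\om)$ for the basis vectors at the sites $0$ and $1$. It has the same null sets as the spectral resolution of $H$. We write $G=(H-z)^{-1}$ and $G_J=(H_J-z)^{-1}$ for the Green's functions at the energy $z$.

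To a large integer $j$ we attach the parameters
$$N:=2^j,\qquad t:=N^{1/100},\qquad k:=\lceil(2\log j)^{1/\beta}\rceil,\qquad\ell:=2^k .$$
They satisfy
\begin{equation}\label{sizes}
\delta_k\le e^{-j^2},\qquad j^2\le\ell\le\exp\bigl(C(\log j)^{1/\beta}\bigr).
\end{equation}
In particular, $\ell$ is eventually smaller than any fixed power of $N$.

\subsection{Eigenvalues seen from the origin}

Let $\tilde f_n$ be the Fourier partial sum of $f_n$ of order $\ell$. On $\T$ we have $\abs{\tilde f_n-f_n}\le Ce^{-c\ell}$ and $\abs{\tilde f_n'},\abs{\tilde f_n''}\le C$. Let $\tilde H$ be the Schr\"odinger matrix on $\Lambda=(-\ell,\ell]$ with potential $\tilde f_n(\theta+n\om)$.

The eigenvalues $E_1>\cdots>E_{2\ell}$ of $\tilde H$ are simple, so they are real analytic on $\T^2$. Let $\varphi_q$ be the real normalized eigenvectors, and put $w_q=\varphi_q(0)^2+\varphi_q(1)^2$. Then $\sum_qw_q=2$. The set of \emph{moving} eigenvalues is
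$$\Mov_j(\theta,\om):=\{E_q\colon\abs{\partial_\theta E_q}>1/t\}.$$

The other eigenvalues carry little weight. The idea of proving this by combining a Wegner-type estimate with a count of nearly critical values is due to M.~Goldstein and W.~Schlag~\cite{GS2}.

\begin{lemma}\label{flat lemma}
For almost every $\om$ and all $j\ge j_0(\om)$,
$$\int_\T\ \sum_{q\colon E_q\in\En\setminus\Mov_j}w_q\ d\theta\le j^{-2}.$$
\end{lemma}

\begin{proof}
Take $\om$ as in Corollary~\ref{LDT}. Let $s=2^{k'}$ be the largest power of $2$ not exceeding $c_2j$. We choose $c_2$ so small that changing the energy and the potential by at most $1/t$ changes $M_J^{\pm1}$, for $\abs{J}=s$, by at most $1$ in norm. For large $j$ we have $k'\ge\log j$, $s<\ell$ and $\abs{\tilde f_n-f_n}\le1/t$. We first show that for every $E\in\En$,
\begin{equation}\label{Wegner}
\int_\T\ \sum_{q\colon\abs{E_q-E}\le1/t}w_q\ d\theta\le2\delta_{k'}+Ce^{-\ga s/2}.
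\end{equation}

The phases at which the pair $(-s,0]$, $(0,s]$ is not good contribute at most $2\delta_{k'}$. At any other phase, let $A=M_{(0,s]}$ and $B=M_{(-s,0]}$. For a real unit vector $u$, with orthogonal unit vector $u^\perp$, we have $\norm{B^\top u^\perp}=\norm{B^{-1}u}$. Hence
$$\norm{AB}\le\norm{Au}\,\norm{B}+\norm{A}\,\norm{B^{-1}u},$$
and so
$$\max\{\norm{Au},\norm{B^{-1}u}\}\ge\frac{\norm{AB}}{\norm{A}+\norm{B}}\ge\frac12\,e^{3\ga s/10}.$$
Apply this to the direction of $(\varphi_q(1),\varphi_q(0))$, where $\abs{E_q-E}\le1/t$. By the choice of $c_2$,
$$w_q\le Ce^{-\ga s/2}\sum_{n\in\{-s,\,1-s,\,s,\,s+1\}}\varphi_q(n)^2 .$$
Summing over $q$ proves~\eqref{Wegner}.

Next let $Q(\theta,E)=\det[E-\tilde H]$, a polynomial of degree at most $2\ell^2$ in $(\cos2\pi\theta,\sin2\pi\theta,E)$. The set of pairs $(\theta,E_q)$ with $E_q\notin\Mov_j$ is
$$\{(\theta,E)\colon Q=0,\ \ t^2(\partial_\theta Q)^2\le(\partial_EQ)^2\}.$$
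A subset of $\R^3$ defined by non-strict polynomial inequalities whose degrees sum to $d$ has at most $Cd^3$ components~\cite{Milnor}. So our set has at most $C\ell^6$ components. Each is the graph of one function $E_q$ over an arc or over $\T$, and $E_q$ varies there by at most $1/t$. Thus all eigenvalues in $\En\setminus\Mov_j$ lie within $1/t$ of at most $C\ell^6$ points of $\En$, and these points do not depend on $\theta$.

By~\eqref{Wegner}, the integral in the statement is at most $C\ell^6(\delta_{k'}+e^{-cj})$. Since $\delta_{k'}\le\exp(-e^{(\log j)^\beta})$, the bound on $\ell$ in~\eqref{sizes} completes the proof.
\end{proof}

\begin{proposition}\label{central prop}
For almost every $(\theta,\om)$, and for $\mu_{\theta,\om}$-almost every $E$ in the interior of $\En$, we have $\dist(E,\Mov_j)\le N^{-3}$ for all large $j$.
\end{proposition}

\begin{proof}
Take $\om$ as in Corollary~\ref{LDT}, and $j$ large. Let $\eta=N^{-4}$ and $z=E+i\eta$, with $E\in\En$. We compare the Borel transforms
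$$g(z):=G(0,0)+G(1,1)=\int\frac{d\mu(E')}{E'-z},\qquad\tilde g(z):=\sum_q\frac{w_q}{E_q-z}.$$
Both are bounded by $2/\eta$.

Suppose that the pair $(-\ell,0]$, $(0,\ell]$ is good at $(\theta,\om,E)$, and let $J=(0,\ell]$. Dirichlet determinants have real zeros in the energy, so their moduli increase when $E$ is replaced by $z$. By Cramer's rule, removing an endpoint of an interval multiplies its determinant at $z$ by a factor of modulus at most $1/\eta$. Hence~\eqref{entries} gives $\norm{M_J(E)}\le2\eta^{-2}\abs{P_J(z)}$, and
$$\abs{G_J(1,\ell)}=\abs{P_J(z)}^{-1}\le2\eta^{-2}e^{-\ga\ell/2}.$$
The resolvent identity across the bond $\{0,1\}$ now gives $\abs{G_\Lambda(n,\ell)}\le4\eta^{-3}e^{-\ga\ell/2}$ for $n=0,1$. The same bound holds for $G_\Lambda(n,1-\ell)$. We apply the resolvent identity twice more, to compare $H_\Lambda$ with $H$ and with $\tilde H$, and get
$$\abs{g(z)-\tilde g(z)}\le C\eta^{-4}e^{-c\ell}.$$
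By Corollary~\ref{LDT} and~\eqref{sizes},
\begin{equation}\label{Borel}
\int_\T\int_\En\abs{g-\tilde g}(E+i\eta)\,dE\,d\theta\le C\eta^{-4}e^{-c\ell}+C\eta^{-1}\delta_k\le j^{-2}.
\end{equation}

Fix a compact interval $\En'$ in the interior of $\En$. Let $Z_j$ be the set of $E\in\En'$ with $\dist(E,\Mov_j)>N^{-3}$, and let $Z_j'\subset\En$ be its $\eta$-neighborhood. Consider
$$\Pi(E'):=\int_{Z_j'}\frac{\eta\,dE}{(E-E')^2+\eta^2}\le\pi .$$
On $Z_j$ we have $\Pi\ge\pi/2$. A point of $\Mov_j$, or of $\R\setminus\En$, is at distance at least $N^{-3}/2$ from $Z_j'$, so $\Pi\le4/N$ there. Therefore
\begin{align*}
\frac\pi2\,\mu(Z_j)&\le\int_{Z_j'}\im g(E+i\eta)\,dE\\
&\le\int_\En\abs{g-\tilde g}(E+i\eta)\,dE+\frac8N+\pi\sum_{q\colon E_q\in\En\setminus\Mov_j}w_q .
\end{align*}
By~\eqref{Borel} and Lemma~\ref{flat lemma}, $\sum_j\int_\T\mu(Z_j)\,d\theta<\infty$. So for almost every $\theta$, $\mu$-almost every energy lies in only finitely many $Z_j$. It remains to exhaust the interior of $\En$ by countably many intervals $\En'$.
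\end{proof}

\subsection{Green's functions on distant intervals}

Let $L:=\lfloor N/t^3\rfloor$ and
$$\Ind_j:=\{m\in\Z\colon N/t\le\abs{m}L\le5N\},\qquad\text{so that }\ \#\Ind_j\le Ct^3 .$$
For $m\in\Ind_j$ consider the open intervals of integers
$$I_m^-:=((m-1)L,\,mL),\qquad I_m^+:=(mL,\,(m+1)L),$$
and let $I_m:=I_m^-\cup\{mL\}\cup I_m^+$.

As in~\cite{BG}, we remove double resonances by varying the parameters along steep lines. Transversality of eigenvalue branches serves a similar purpose in~\cite{SW}. Here all of the motion comes from the eigenvalues at the origin, so we need no information about the background on the distant interval.

\begin{lemma}\label{transversality}
Let $j$ be large, $m\in\Ind_j$, $I\in\{I_m,I_m^-,I_m^+\}$ and $\kappa>0$. Then
$$\iint_{\T^2}\#\{\text{eigenvalues of $H_I$ within $\kappa$ of $\Mov_j$}\}\,d\theta\,d\om\le t^3L\,\kappa .$$
\end{lemma}

\begin{proof}
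Let $n=mL$. The coordinates $(x,\om)=(\theta+n\om,\om)$ preserve the measure on $\T^2$. Fix $x$, and let a dot denote the derivative in $\om$. The phase at a site $n'$ is $x+(n'-n)\om$. By first order perturbation theory, every eigenvalue $E^I$ of $H_I$, and every $E_q$, satisfy
$$\abs{\dot E^I}\le CL,\qquad\abs{\dot E_q+n\,\partial_\theta E_q}\le C\ell .$$
Put $\sigma=\abs{n}/t$. Then $\sigma\ge N/t^2$, which is much larger than $L$ and $\ell$. Hence $\abs{\dot E^I}\le\sigma/8$ everywhere, while $\abs{\dot E_q}\ge\sigma/2$ wherever $E_q\in\Mov_j$.

The sum $\Sigma_q=E_1+\cdots+E_q$ is the maximum of $\tr(\tilde H\mathsf P)$ over orthogonal projections $\mathsf P$ of rank $q$. The second derivative of $\tilde H$ has norm at most $Cn^2$, so $\ddot\Sigma_q\ge-C\ell n^2$. Since $\Sigma_q$ is periodic, $\int_\T\abs{\ddot\Sigma_q}\le C\ell n^2$. It follows that $\int_\T\abs{\ddot E_q}\le C\ell n^2$.

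Consider those components of $\{\om\colon\abs{\dot E_q}>\sigma/4\}$ on which $\abs{\dot E_q}$ reaches $\sigma/2$. They are proper arcs, because $E_q$ is periodic. On each of them $\dot E_q$ varies by at least $\sigma/4$, so there are at most $C\ell n^2/\sigma$ of them. On each of them $E_q-E^I$ is monotone, with slope at least $\sigma/8$ in modulus. Thus
$$\meas\{\om\colon E_q\in\Mov_j,\ \abs{E_q-E^I}\le\kappa\}\le C\,\frac{\ell n^2}{\sigma}\cdot\frac{\kappa}{\sigma}=C\ell\,t^2\kappa .$$
Sum over the $2\ell$ values of $q$ and the at most $2L$ eigenvalues of $H_I$, and integrate in $x$. Since $C\ell^2\le t$, the lemma follows.
\end{proof}

\begin{proposition}\label{distant prop}
For almost every $(\theta,\om)$ the following holds for all large $j$. If $E\in\En$, $\dist(E,\Mov_j)\le N^{-3}$ and $m\in\Ind_j$, then
$$\norm{(H_{I_m}-E)^{-1}}\le2N^2\qquad\text{and}\qquad\log\abs{P_{I_m^\pm}(\theta,\om,E)}\ge(\ga-t^{-1/2})L .$$
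\end{proposition}

\begin{proof}
Let $\eta=t^{-9}$. We claim that outside a subset of $\T^2$ of measure $C/t$, the following hold for all $m\in\Ind_j$.
\begin{enumerate}[(i)]
\item The matrices $H_{I_m}$ and $H_{I_m^\pm}$ have no eigenvalue within $N^{-2}$ of $\Mov_j$.
\item The matrices $H_{I_m^\pm}$ have at most $L/t$ eigenvalues within $2t^{-8}$ of $\Mov_j$.
\item $\log\abs{P_{I_m^\pm}(\theta,\om,E+i\eta)}\ge\ga L-C(L/t)\log N$ for all $E\in\En$.
\end{enumerate}
By Lemma~\ref{transversality} and Markov's inequality, (i) fails on a set of measure at most $Ct^6LN^{-2}\le C/t$, and (ii) on a set of measure at most $Ct^3\cdot t^{-4}$.

To prove (iii), let $I=I_m^\pm$. Cut $I$ into at most $L/t$ consecutive intervals $B$ with lengths between $t$ and $3t$. Removing one bond is a perturbation of rank two and norm one. At the energy $E+i\eta$ it multiplies the modulus of the determinant by at most $(1+1/\eta)^2$. So at that energy,
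\begin{equation}\label{cutting}
\log\abs{P_I}\ge\sum_B\log\abs{P_B}-C(L/t)\log N .
\end{equation}
Let $n_B$ be the first site of $B$. For $\xi=(\alpha,E)\in\T\times\En$ put
$$g_{B,\xi}(x):=\log\abs{P_B(x-n_B\alpha,\alpha,E+i\eta)} .$$
The sum in~\eqref{cutting} equals $\sum_Bg_{B,(\om,E)}(\theta+n_B\om)$. We have $\abs{g_{B,\xi}}\le Ct\log N$, and $g_{B,\xi}$ is Lipschitz in $\xi$ with constant $Ct^2/\eta=Ct^{11}$. By~\eqref{H2}, and since adding $i\eta$ increases $\abs{P_B}$, the mean of $g_{B,\xi}$ is at least $\ga\abs{B}$.

For a fixed $\xi$, pairwise independence and Chebyshev's inequality give
$$\sum_Bg_{B,\xi}(\theta+n_B\om)\ge\ga\abs{I}-L/t$$
outside a set of measure $Ct^3(\log N)^2/L$. Impose this for all the intervals $I$, and for all $\xi$ in a $t^{-11}$-net of $\T\times\En$ with at most $Ct^{22}$ points. The total measure removed is at most $Ct^{28}(\log N)^2/L\le1/t$. Passing from $(\om,E)$ to the nearest point of the net changes the sum by at most $CL/t$. This proves (iii), and the claim.

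By the Borel--Cantelli lemma, (i)--(iii) hold for almost every $(\theta,\om)$ and all large $j$. Let $E$ be as in the statement. The resolvent bound follows from (i). For $I=I_m^\pm$, all eigenvalues $E^I$ of $H_I$ are at distance at least $N^{-2}/2$ from $E$, and at most $L/t$ of them are within $t^{-8}$ of $E$. Hence
$$\log\frac{\abs{P_I(E+i\eta)}}{\abs{P_I(E)}}=\frac12\sum_{E^I}\log\Bigl(1+\frac{\eta^2}{(E-E^I)^2}\Bigr)\le\frac L{t^2}+C\,\frac Lt\log N .$$
Together with (iii), this gives the lower bound on the determinant.
\end{proof}

\subsection{The proof of localization}

We now prove Theorem~\ref{general thm}. Fix $(\theta,\om)$ for which Propositions~\ref{central prop} and~\ref{distant prop} both hold. By the theorem on generalized eigenfunctions (see~\cite{DF}), for $\mu$-almost every $E$ there is a nonzero solution of
\begin{equation}\label{gen ev}
H\psi=E\psi,\qquad\abs{\psi_n}\le C_\psi(1+\abs{n}).
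\end{equation}
Let $E$ be an interior point of $\En$ with $\dist(E,\Mov_j)\le N^{-3}$ for all large $j$, and let $\psi$ satisfy~\eqref{gen ev}. Below, $o(1)$ refers to $j\to\infty$.

For $m\in\Ind_j$ write $I_m=(a,b)$, where $a=(m-1)L$ and $b=(m+1)L$. With Green's functions taken at the energy $E$, we have for $n\in I_m$
\begin{equation}\label{Poisson}
\psi_n=-G_{I_m}(n,a+1)\,\psi_a-G_{I_m}(n,b-1)\,\psi_b .
\end{equation}
Cramer's rule and Proposition~\ref{distant prop} give
$$\abs{G_{I_m}(mL,b-1)}=\frac{\abs{P_{I_m^-}}}{\abs{P_{I_m}}}=\frac{\abs{G_{I_m}(mL,mL)}}{\abs{P_{I_m^+}}}\le2N^2e^{-(\ga-t^{-1/2})L}.$$
The same bound holds for $G_{I_m}(mL,a+1)$. Therefore
\begin{equation}\label{one step}
\abs{\psi_{mL}}\le e^{-(\ga-o(1))L}\max\bigl\{\abs{\psi_{(m-1)L}},\abs{\psi_{(m+1)L}}\bigr\}\qquad\text{for all }m\in\Ind_j .
\end{equation}

Let $N\le\abs{n}<2N$, and choose $m$ with $n\in I_m$. By~\eqref{Poisson},
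$$\abs{\psi_n}\le4N^2\max\bigl\{\abs{\psi_{(m-1)L}},\abs{\psi_{(m+1)L}}\bigr\}.$$
Starting from $m\pm1$, we can iterate~\eqref{one step} at least $\lfloor(\abs{n}-N/t)/L\rfloor-2$ times without leaving $\Ind_j$. We then use~\eqref{gen ev} and obtain
$$\abs{\psi_n}\le C\,C_\psi N^3\,e^{-(\ga-o(1))(\abs{n}-N/t-3L)}\le e^{-(\ga-o(1))\abs{n}} .$$
This holds for all large $j$, so $\psi$ decays with rate $\ga$.

By Proposition~\ref{central prop}, it follows that $\mu$-almost every interior point of $\En$ is an eigenvalue. Hence the spectrum is pure point there. Finally, every eigenvalue is an atom of $\mu$, so the argument applies to each eigenvalue in the interior of $\En$ and to its eigenfunction. This proves Theorem~\ref{general thm}, and with it Theorem~\ref{thm}. \qed

\end{document}
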